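\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[unicode]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\hY}{\widehat{Y}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sel}{\mathrm{Sel}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\sgn}{sgn}

\title[Cubic fields with class group of exact $2$-rank $1$, $2$ or $3$]{Infinitely many cubic fields of each signature with class group of exact $2$-rank $1$, $2$ or $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

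\begin{document}

\begin{abstract}
For each of $r=1,2,3$, we show that infinitely many totally real cubic fields, and infinitely many complex ones, have class group of $2$-rank exactly $r$.
\end{abstract}

\maketitle

\section{Introduction}

According to the heuristics of Cohen, Lenstra, Martinet and Malle, every integer $r\ge 0$ should equal $\rk_2\,\Cl_K$ for infinitely many cubic fields $K$ of either signature. Bhargava \cite{Bha05} proved this for $r=0$. Recently, Bhargava, Shankar, Siad and Swaminathan \cite{BSSS26} proved it for $r=1$ and totally real fields. For complex fields they showed that at least one of the ranks $1$ and $2$ occurs infinitely often, and they pointed to conjectural moment estimates that would yield real fields of rank $2$.

We settle all ranks up to $3$, in both signatures.

\begin{theorem}\label{thm:main}
Let $r\in\{1,2,3\}$. There are infinitely many totally real cubic fields, and infinitely many complex cubic fields, whose class group has $2$-rank exactly $r$.
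\end{theorem}

The fields are cubic resolvents of binary quartic forms that take square values at two or three fixed points of $\mathbb{P}^1$. The proof has the shape of the \emph{anomaly approach} of \cite{BSSS26}: we exhibit a thin family in which $\rk_2\,\Cl\ge r$ always holds, and show that the average of $\lvert\Cl[2]\rvert$ in it is less than $2^{r+1}$.

Lower bounds for the rank have long been available. Nakano \cite{Nak88}, Kulkarni \cite{Kul18} and Gillibert--Levin \cite{GL19} found infinite families of cubic fields of $2$-rank at least $6$, $8$ and $11$, but their constructions do not determine the rank. In the other direction, moments of $\lvert\Cl[2]\rvert$ have been computed or bounded for all cubic fields \cite{Bha05}, for monogenised fields \cite{BHS20,BSS25} and for unit-monogenised fields \cite{SSS23}. The closest precedent for our families is the work of Bhargava--Ho \cite{BH22} on Selmer groups of elliptic curves with one or two marked points, which rests on orbits in coregular representations.

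To carry three marked classes we replace the representation by a flag variety. Three quaternary quadratic forms of square determinant which are split and sum to zero define an isotropic $4$-plane in a $12$-dimensional quadratic space. Thus the objects to be counted are $\SO_4^3$-orbits of rational points on an orthogonal Grassmannian. The main term comes from the equidistribution theorem of Franke--Manin--Tschinkel and Peyre \cite{FMT89,Pey95}, and we control the cusps one Bruhat cell at a time. For $r\le2$ the ordinary Grassmannian $\mathrm{Gr}(4,8)$ is used in the same way.

Several other ideas are borrowed. The description of pairs of quadratic forms by ideal classes goes back to Bhargava and to Wood \cite{Woo14}, and its use for square roots of the different to Swaminathan \cite{Swa20}. That a single local condition can lower the average of $\lvert\Cl[2]\rvert$ was observed in \cite{BHS20}, and Shnidman--Siad \cite{SS25} relate this phenomenon to Hecke's theorem on the different; it is what lets us treat complex fields. Our squarefree sieve adapts the method of Bhargava--Shankar--Wang \cite{BSW22}.

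The argument is quantitative.

\begin{theorem}\label{thm:quant}
Let $r\in\{1,2,3\}$ and fix a signature. For all large $X$, the cubic fields $K$ of that signature satisfy
\[
\#\{K:\lvert\Disc K\rvert<X \text{ and } \rk_2\,\Cl_K=r\}\gg
\begin{cases}X^{2/3}&\text{if } r=1,2,\\ X^{7/12}&\text{if } r=3.\end{cases}
\]
\end{theorem}

For real fields of rank $1$, the bound $X^{5/6}$ of \cite{BSSS26} is stronger.

We do not reach any $r\ge4$. The statement for all $r$ would imply that the $2$-ranks of class groups of cubic fields are unbounded, which to our knowledge is open. Prescribing a fourth square value leads to $4$-planes on an intersection of two quadrics in $16$ variables, and we do not know how to count those.

\section{Proofs}

Fix $r$ and a signature, which we call the \emph{real} or the \emph{complex} case. Put $k=\max(r,2)$ and $\iota=10-k$. The index $i$ runs over $1,\dots,k$.

\subsection{A family with marked classes}\label{sec:family}

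Let $B$ be affine $5$-space, with coordinates $b=(u_1,\dots,u_k,s_1,\dots,s_{5-k})$. Let scalars act on $B$ with weight $1$ on each $u_i$ and weight $2$ on each $s_j$, so that the weights sum to $\iota$. Set
\[
g=g_b=u_1^2x_1^4+s_1x_1^3x_2+s_3x_1^2x_2^2+s_2x_1x_2^3+u_2^2x_2^4,
\]
where, if $k=3$, we define $s_3$ by the condition $g(1,1)=u_3^2$. The discriminant $\Delta$ of $g$ has weight $12$. Let $B^\circ$ be the locus where $u_1\cdots u_k\Delta\ne0$. For a point $b$ of $B^\circ$ over a field $L$, put
\[
F=F_b=L[\theta]/(g(\theta,1)),\qquad \ell_1=1,\quad \ell_2=-\theta,\quad \ell_3=\theta-1,
\]
and write $g'(\theta)$ for the derivative of $g(x,1)$ at $\theta$. We have $\Nm(\ell_i)=(u_i/u_1)^2$. Conversely, any generator $\theta$ of a quartic \'etale algebra for which the $\Nm(\ell_i)$ are nonzero squares arises from some $b$.

Let $S$ be the set of primes up to a bound $M_0\ge11$, to be chosen in \S\ref{sec:end}. For $p\in S$ choose $b_p\in B^\circ(\Q_p)\cap\Z_p^5$ as follows.
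\begin{itemize}
\item For $p=7$, take $\theta=(2,3,4,6)\in\Q_7^4$. Then none of $\theta$, $1-\theta$, $\theta(1-\theta)$ lies in $\Q_7^\times F^{\times2}$.
\item For $(r,p)=(1,11)$, take $\theta=(11,44,1,4)\in\Q_{11}^4$.
\item Otherwise take $\theta=9/25+p^Nz$, with $N$ so large that $\theta$ and $1-\theta$ are squares in $F$. Here $z$ generates the product of $\Q_3$ and its unramified cubic extension if $p=3$, the unramified quartic extension if $p=5$, and $\Q_p^4$ in all other cases. For $p=2$ we take $z=(0,4,1,3)$, so that \emph{the four valuations of $g'(\theta)$ do not all have the same parity}.
\end{itemize}
Let $D_p\subset B^\circ(\Q_p)\cap\Z_p^5$ be a $\Z_p^\times$-stable compact open neighbourhood of $b_p$ on which $F_b$, the square classes of the $\ell_i$ and the valuations of $g'(\theta)$ are constant. For $p\notin S$, let $D_p=\{b\in\Z_p^5:p^2\nmid\Delta\}$.

Let $\Omega\subset B^\circ(\R)$ be the union of a small closed box and its image under the scalar $-1$. We choose the box so that on it $g(x,1)$ has four real roots in the real case and two in the complex case, all in $(0,1)$. Our family is
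\[
\cF(T)=\{b\in\Z^5\cap T\cdot\Omega: b\in D_p\text{ for all }p\}.
\]
For $b\in\cF(T)$, the conditions at $3$ and $5$ make $F$ an $S_4$-quartic field. Its cubic resolvent field $K=K_b$ has the chosen signature, and $\lvert\Disc K\rvert\le\lvert\Delta\rvert\ll T^{12}$. We write $c=c(b)=\rk_2\,\Cl_K$.

\begin{lemma}\label{lem:local}
Let $b\in\cF(T)$. Every inertia group acts on the roots of $g$ trivially or through a transposition. For $p\notin S$, put $\mathfrak{o}=\mathcal{O}_F\otimes\Z_p$ and $\mathfrak{a}=\mathfrak{o}+\theta\mathfrak{o}$. Then $\ell_i\mathfrak{a}^{-1}=\mathfrak{c}_i^2$ for integral ideals $\mathfrak{c}_i$ of norm $u_i\Z_p$, and $\mathfrak{c}_1$, $\mathfrak{c}_2$ are coprime. In particular, the $\ell_i$ have even valuation at every prime of $F$, except above $11$ when $r=1$.
\end{lemma}

\begin{proof}
The field $F$ is unramified at the primes of $S$, and $p^2\nmid\Disc F$ for $p\notin S$. This gives the first claim.

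Let $p\notin S$. Then $g\not\equiv0\pmod p$, so by Gauss's lemma the integral ideal $\ell_i\mathfrak{a}^{-1}$ has norm $u_i^2\Z_p$. It is supported at the primes where $\theta$ reduces to $\infty$, $0$ or $1$, for $i=1,2,3$ respectively. If this point were a multiple root of $g$ modulo $p$, then $p^2$ would divide the value $u_i^2$ of $g$ there, and hence would divide $\Delta$. By Hensel's lemma, $\ell_i\mathfrak{a}^{-1}$ is therefore trivial or a power of one prime of degree one, and the exponent is $2v_p(u_i)$. Finally $\ell_1\mathfrak{a}^{-1}+\ell_2\mathfrak{a}^{-1}=\mathfrak{o}$.
\end{proof}

Let $P=\mathrm{Res}_{F/\Q}\,\mu_2$, let $P_0$ be the kernel of the norm $P\to\mu_2$, and let $V=P_0/\mu_2$. Classes in $H^1(\Q,P_0)$ are represented by pairs $(\alpha,n)\in F^\times\times\Q^\times$ with $\Nm(\alpha)=n^2$, modulo pairs $(\gamma^2,\Nm(\gamma))$. We also have $\mathrm{Res}_{K/\Q}\,\mu_2\cong V\oplus\mu_2$. So, by Shapiro's lemma and class field theory, the classes in $H^1(\Q,V)$ that are unramified at all primes and trivial at $\infty$ form a group $H^1_{\mathrm{ur}}$ of order $2^c$.

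\begin{lemma}\label{lem:marked}
We have $c(b)\ge r$ for all $b\in\cF(T)$. Given $K_b$, there are at most $2^{c}-1$ possibilities for $F_b$.
\end{lemma}

\begin{proof}
The Klein four-group in $S_4$ is isomorphic to $V$ as a Galois module, and it makes the set of roots of $g$ into a $V$-torsor. Let $\chi_1\in H^1(\Q,V)$ be the class of this torsor.\footnote{This is the classical correspondence of Heilbronn \cite{Hei71}.} It is nonzero and determines $F$. Every inertia group fixes a root, as does complex conjugation. Hence $\chi_1\in H^1_{\mathrm{ur}}$, which proves the second claim.

For $2\le i\le r$, let $\chi_i$ be the image of $(-\ell_i,u_i/u_1)\in H^1(\Q,P_0)$. Over a subgroup that fixes a root, $P_0$ is a direct summand of $P$, so $(\alpha,n)$ restricts trivially as soon as $\alpha$ does. Now $-\ell_i$ has even valuations, and is a square above $2$ and $\infty$. Hence $\chi_i\in H^1_{\mathrm{ur}}$. At $7$ the class $\chi_1$ vanishes, while $\chi_2,\dots,\chi_r$ are linearly independent. So $\chi_1,\dots,\chi_r$ are independent.
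\end{proof}

\subsection{Square roots of the different}

For $\beta\in F^\times$, let $Q_\beta$ be the bilinear form $\Tr(\beta vv')$ on $F$. Let $\mathfrak{d}$ be the different of $F$. Call $\beta\in F^\times/F^{\times2}$ \emph{admissible} if $\beta\mathfrak{d}$ is the square of a fractional ideal and $Q_\beta$ has signature $(2,2)$.

\begin{lemma}\label{lem:hecke}
Let $b\in\cF(T)$. The number of admissible classes is at least $3\cdot2^c$ in the real case, and at least $2\cdot2^c$ in the complex case. If $\beta$ is admissible, then each $Q_{\beta\ell_i}$ is split over $\Q$.
\end{lemma}

\begin{proof}
Let $\Sel\subset F^\times/F^{\times2}$ consist of the classes with even valuations, and let $\Sel^+$ be the subgroup of positive (hence square) norm. Let $u\in\{1,2\}$ be the unit rank of $K$. We first show that
\begin{equation}\label{eq:sel}
\lvert\Sel^+\rvert\ge2^{c+u}.
\end{equation}
The classes in $K^\times/K^{\times2}$ with even valuations and square norm form a subgroup of $H^1(\Q,V)$ of order $2^{c+u}$. Let $\chi$ be one of them. At every place, $\chi$ lifts to a local class $(\alpha,n)$ for $P_0$, and at finite places we can take $\alpha$ to have even valuations. Indeed:
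\begin{itemize}
\item at odd $p$, the class $\chi$ is unramified, and $P_0\to V$ is surjective on inertia invariants by Lemma \ref{lem:local};
\item at $2$, and at $\infty$ in the real case, the Galois action is trivial and $P_0\to V$ splits;
\item in the complex case, $H^1(\R,V)=0$.
\end{itemize}
The obstruction to a global lift lies in $\mathrm{Br}(\Q)[2]$, so it vanishes. A global lift differs from the local one at $p$ by an element of $\Q_p^\times$. After multiplying it by a suitable squarefree integer, we therefore obtain a lift $(\alpha,n)$ with $\alpha\in\Sel^+$. There are $2\lvert\Sel^+\rvert$ such pairs in $H^1(\Q,P_0)$, and the nontrivial pair $(-1,1)$ maps to zero in $H^1(\Q,V)$. This proves \eqref{eq:sel}.

Let $\Theta$ be the set of classes $\beta$ for which $\beta\mathfrak{d}$ is a square. By Hecke's theorem \cite[Theorem 176]{Hec81}, the class of $\mathfrak{d}$ is a square in $\Cl_F$. So $\Theta$ is nonempty, and is a coset of $\Sel$. If $\beta I^2=\mathfrak{d}^{-1}$, then $I$ is a unimodular lattice for $Q_\beta$. Thus for $\beta\in\Theta$ the determinant of $Q_\beta$ is $(-1)^{n(\beta)}$ modulo squares, where $n(\beta)$ is the number of negative eigenvalues.

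We use the following observation. Let $R$ be a set of real places of $F$, of even size, such that $\prod_{\sigma\in R}\sgn_\sigma$ is trivial on $\Sel$. By class field theory there is an element $\delta$, negative exactly at $R$, such that $F(\sqrt\delta)/F$ is unramified at all primes. For $\beta\in\Theta$, the forms $Q_\beta$ and $Q_{\beta\delta}$ have trivial Hasse invariant at odd primes. Over $\Q_2$ they are $\langle\beta_j\rangle$ and $\langle\beta_j\delta_j\rangle$, for units $\beta_j$ and $\delta_j$ with $\delta_j\equiv1\pmod4$, so they have the same Hasse invariant there too. Reciprocity now gives
\begin{equation}\label{eq:hasse}
\binom{n(\beta\delta)}{2}\equiv\binom{n(\beta)}{2}\pmod2.
\end{equation}

Suppose that $n(\beta)$ is odd for every $\beta\in\Theta$. Then $\Sel=\Sel^+$, so we may take $R$ to be the set of all real places. This gives $n(\beta\delta)=4-n(\beta)$, contradicting \eqref{eq:hasse}. Hence the $\beta\in\Theta$ with $n(\beta)$ even form a coset $\Theta^+$ of $\Sel^+$.

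In the complex case, all of $\Theta^+$ is admissible. In the real case, suppose that some $\beta_0\in\Theta^+$ is not admissible, so that $\beta_0$ is totally positive or totally negative. We claim that $\Sel^+$ surjects onto the group of sign vectors with product $1$, modulo $\pm1$, which has order $4$. If not, then $\prod_{\sigma\in R}\sgn_\sigma$ is trivial on $\Sel^+$ for some $R$ of size $2$. Replacing $R$ by its complement if necessary, we may assume that it is trivial on $\Sel$. Then $n(\beta_0\delta)=2$ and $n(\beta_0)\in\{0,4\}$, again contradicting \eqref{eq:hasse}. So at least three quarters of $\Theta^+$ is admissible. With \eqref{eq:sel}, this proves the lower bounds.

Finally, let $\beta$ be admissible. A quaternary form of square determinant is split if and only if all its Hasse invariants agree with those of the split form. So $Q_\beta$, which is split at $\infty$ and at odd primes, is split. For $i\ge2$, the form $Q_{\beta\ell_i}$ has square determinant and is isometric to $-Q_\beta$ at $2$ and $\infty$. By Lemma \ref{lem:local} it has a unimodular lattice at all odd primes with at most one exception. By reciprocity it is split as well.
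\end{proof}

\subsection{Orbits on a flag variety}\label{sec:orbits}

Let $\Lambda$ be the sum of two hyperbolic planes over $\Z$. Put $E=\Lambda^k$ and $G=\SO(\Lambda)^k$. The Tamagawa number of $G$ is $2^k$. Let $Y$ be the variety of all $4$-planes $W\subset E$ if $k=2$, and of isotropic $4$-planes if $k=3$. In both cases $\dim Y=6k+4$, the Pl\"ucker bundle $\mathcal{O}(1)$ generates $\mathrm{Pic}\,Y$, and the canonical bundle is $\mathcal{O}(-\iota)$. Let $\hY\subset\wedge^4E\setminus\{0\}$ be the cone over $Y$. It carries a $G$-invariant gauge form $\omega$, homogeneous of degree $\iota$. By $\hY(\Z_p)$ we mean the set of \emph{primitive} vectors.

Let $w\in\hY$ lie over $W$. Let $\pi_i\colon W\to\Lambda$ be the projections, and let $A_i$ be the pullback of the form of $\Lambda$ by $\pi_i$. If $k=3$, then $A_1+A_2+A_3=0$. Using a basis of $W$ whose wedge is $w$, put
\[
u_i=\det\pi_i,\qquad g=\det(x_1A_1+x_2A_2).
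\]
This defines a $G$-invariant morphism $\inv\colon\hY\to B$ that commutes with scalars.

Let $L$ be a field of characteristic zero, and suppose that $w\in\hY(L)$ has $b=\inv(w)\in B^\circ(L)$. The self-adjoint operator $\theta=-A_1^{-1}A_2$ makes $W$ a free $F_b$-module of rank one. A choice of generator identifies $W$ with $F_b$ and $A_i$ with $Q_{\beta\ell_i}$. The class $\beta\in F_b^\times/F_b^{\times2}$ depends only on the orbit of $w$.

\begin{lemma}\label{lem:orbits}
A class $\beta$ arises from a $G(L)$-orbit over $b$ if and only if every $Q_{\beta\ell_i}$ is split. The stabiliser of a point over $b$ is $P_0(L)$. If $\beta$ arises, then the sum of $1/\lvert P_0(L)\rvert$ over the orbits with class $\beta$ is $2/\lvert\mu_2(F_b)\rvert$.
\end{lemma}

\begin{proof}
Suppose the forms are split. There are two elements $\pm w\in\wedge^4F_b$ on which $Q_\beta$ has determinant $u_1^2$. For each of them there are isometries $\pi_i\colon(F_b,Q_{\beta\ell_i})\to\Lambda\otimes L$ of determinant $u_i$, unique up to $G(L)$. The automorphisms of the pencil are the elements $\gamma\in\mu_2(F_b)$, and $\gamma$ multiplies $w$ by $\Nm(\gamma)$. The lemma follows.
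\end{proof}

We say that $w$ is \emph{distinguished} if $\beta g'(\theta)\in\ell\cdot L^\times F_b^{\times2}$, where $\ell$ is one of the $\ell_i$, or $k=3$ and $\ell=\ell_2\ell_3$. By the condition at $2$, \emph{admissible classes give orbits that are not distinguished}.

The basic distinguished class is $\beta=1/g'(\theta)$. Put $\zeta_2=u_1^2\theta^2+s_1\theta+s_3$ and $\zeta_3=\theta\zeta_2+s_2$. By Euler's formula for the dual basis of $1,\theta,\theta^2,\theta^3$, the Gram matrices for this $\beta$ in the basis $1,u_1\theta,\zeta_2,\zeta_3$ are
\begin{equation}\label{eq:section}
A_1=\begin{pmatrix}0&0&0&1\\0&0&u_1&0\\0&u_1&s_1&s_3\\1&0&s_3&s_2\end{pmatrix},\qquad
A_2=-\begin{pmatrix}0&0&1&0\\0&1&0&0\\1&0&s_3&0\\0&0&0&-u_2^2\end{pmatrix},
\end{equation}
and $\det(x_1A_1+x_2A_2)=g$.

Fix an invariant top form on $G$, and use it to define Haar measures $d\gamma$.

\begin{lemma}\label{lem:jacobian}
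There is a constant $j\in\Q^\times$ such that, for all $p\le\infty$ and all measurable $\phi\ge0$,
\[
\int_{\hY(\Q_p)}\phi\,\lvert\omega\rvert=\lvert j\rvert_p\int_{B^\circ(\Q_p)}\ \sum_{w\in G(\Q_p)\backslash\inv^{-1}(b)}\frac1{\lvert P_0(\Q_p)\rvert}\int_{G(\Q_p)}\phi(\gamma w)\,d\gamma\,db.
\]
\end{lemma}

\begin{proof}
The geometric fibres over $B^\circ$ are single orbits with finite stabiliser. So the contraction of $\omega$ with a basis of $\mathrm{Lie}\,G$ equals $\inv^*(j\,db)$ for a nonzero rational function $j$ on $B$. It suffices to show that $j$ is constant.

The function $j$ has weight $\iota-\iota=0$, and it is regular wherever $\inv$ has an \'etale-local section. The matrix $A_1$ in \eqref{eq:section} is the pullback, by $\mathrm{diag}(1,u_1,1,1)$, of a polynomial matrix of determinant $1$. Hence \eqref{eq:section} provides such sections wherever $u_2\cdots u_k\ne0$. Permuting the factors of $E$, we get sections wherever at most one $u_i$ vanishes. Thus $j$ is regular in codimension one, so it is a polynomial of weight zero.
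\end{proof}

\subsection{Counting orbits}\label{sec:count}

Call $\phi=\prod_{p\le\infty}\phi_p\ge0$ a \emph{test function} on $\hY(\A)$ if:
\begin{itemize}
\item $\phi_\infty$ is continuous, even and compactly supported;
\item for finite $p$, the function $\phi_p$ is locally constant, $\Z_p^\times$-invariant and compactly supported;
\item for almost all $p$, it is $\vol(G(\Z_p))^{-1}$ times the indicator function of $\hY(\Z_p)$.
\end{itemize}
Let $\phi_T$ be obtained from $\phi$ by replacing $\phi_\infty(w)$ with $\phi_\infty(w/T)$. Rational points on flag varieties satisfy Manin's asymptotic with Peyre's constant, and are equidistributed for the Tamagawa measure \cite{FMT89}, \cite[\S6]{Pey95}. Written on the cone,\footnote{If $\tau_p$ are Peyre's local measures, then $\hY(\Z_p)$ has volume $(1-1/p)\tau_p(Y(\Q_p))$, and the real unit ball in $\hY$ has volume $2\tau_\infty(Y(\R))/\iota$. Each rational point of $Y$ has two primitive lifts.} this says that for every test function
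\begin{equation}\label{eq:peyre}
\sum_{w\in\hY(\Q)}\phi_T(w)=\Bigl(\int_{\hY(\A)}\phi\,\lvert\omega\rvert+o(1)\Bigr)T^\iota.
\end{equation}
We will integrate translates of \eqref{eq:peyre} over $G(\A)/G(\Q)$. This requires a uniform bound in the cusps.

Give each copy of $\Lambda$ a hyperbolic basis. For $y=(y_i,y_i')_i$ with $y_i\ge\lvert y_i'\rvert$, let $a_y\in G(\R)$ act on the $i$-th copy as $\mathrm{diag}(e^{-y_i},e^{-y_i'},e^{y_i'},e^{y_i})$. The group $G$ is split and has class number one. So reduction theory \cite[Chapters 4 and 5]{PR94} gives a compact set $\mathcal{C}\subset G(\R)$ such that, for $f\ge0$,
\begin{equation}\label{eq:siegel}
\int_{G(\R)/G(\Z)}f\ll\int\sup_{\kappa\in\mathcal{C}}f(\kappa a_y)\,e^{-2\sum_iy_i}\,dy.
\end{equation}
The same holds for $G(\A)/G(\Q)$, with $\mathcal{C}\times G(\widehat\Z)$ in place of $\mathcal{C}$.

Write $y(f)$ for the logarithm of the eigenvalue of $a_y$ on a basis vector $f$. Divide the range of $y$ into finitely many \emph{chambers}. On each chamber the basis can be ordered as $f_1,\dots,f_{4k}$, with $y(f_1)\le\dots\le y(f_{4k})$ and with $f_l$ dual to $f_{4k+1-l}$. The chamber then consists of the sums
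\[
y=\sum_{m=1}^{2k}t_my^{(m)},\qquad t_m\ge0,
\]
where $y^{(m)}$ is $-1$ on the first $m$ basis vectors, $1$ on the last $m$, and $0$ on the others. The span $E^{(m)}$ of $f_1,\dots,f_m$ is a sum of isotropic subspaces $E_i$ of the copies of $\Lambda$, of dimensions $m_i\le2$. If $h_m$ is the number of nonzero $m_i$, then
\begin{equation}\label{eq:haar}
2\sum_iy_i=\sum_m2h_mt_m.
\end{equation}

Fix a chamber. Let $U$ be the group of upper unitriangular elements of $\mathrm{SL}(E)$ if $k=2$, and of $\SO(E)$ if $k=3$. Its orbits on $Y$ are the Bruhat cells $C_J$. Here $J$ is a set of four basis vectors whose wedge $w_J$ lies in $\hY$, and $C_J$ is the orbit of their span. Put $\lambda_J(y)=\sum_{f\in J}y(f)$.

Up to an overall sign, the weights on the tangent space of $Y$ at the span of $J$ are the following linear forms.
\begin{itemize}
\item If $k=2$: the forms $y(f)-y(f')$ with $f\in J$ and $f'\notin J$.
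\item If $k=3$: the forms $y(f)-y(f')$, where $f\in J$ and neither $f'$ nor its dual is in $J$, and the forms $y(f)+y(f')$ for pairs $\{f,f'\}\subset J$.
\end{itemize}
Each form has constant sign on the chamber, and the positive ones belong to the tangent space of $C_J$. Let $\sigma_J$ be the sum of the positive forms and $-\nu_J$ the sum of the negative ones. Then $\sigma_J-\nu_J=\iota\lambda_J$.

\begin{lemma}\label{lem:cell}
Uniformly for $y$ in the chamber, the number of integral vectors $w\in\hY(\Q)$ over $C_J$ with $\lVert a_yw\rVert\le T$ is $\ll T^\iota e^{\nu_J(y)}$. If $C_J$ is not the open cell, it is
\[
\ll T^\iota e^{\nu_J(y)}\bigl(Te^{-\lambda_J(y)}\bigr)^{-1/8}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal{N}(R)$ be the number of these $w$ with $\lVert w\rVert\le R$. Consider the measure
\[
\mu=\int_{U(\R)/U(\Z)}\sum_w\delta_{xw}\,dx,
\]
where $w$ runs over all integral vectors over $C_J$. It is a sum of invariant measures on the orbits $U(\R)\cdot nw_J$, for $n\in\Z\setminus\{0\}$. The linear map $e^{-\lambda_J(y)}a_y$ preserves each of these orbits and multiplies volumes on it by $e^{-\sigma_J(y)}$. Moreover $a_yxa_y^{-1}$ stays bounded when $x$ lies in a fixed compact fundamental set for $U(\R)/U(\Z)$. So for suitable constants $C$ and $C'$, the number to be estimated is
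\[
\ll\mu\{\lVert a_yw\rVert\le CT\}=e^{\sigma_J}\mu\{\lVert w\rVert\le CTe^{-\lambda_J}\}\ll e^{\sigma_J}\mathcal{N}(C'Te^{-\lambda_J}).
\]
Manin's asymptotic gives $\mathcal{N}(R)\ll R^\iota$ for all $R>0$. This proves the first bound.

For the second, it suffices to show that $\sum_{W\in C_J(\Q)}\mathrm{ht}(W)^{-s}$ converges for $s>\iota-1$. The cell is a principal homogeneous space for a subgroup $U_J\subset U$, and $U_J(\Q)\backslash U_J(\A)$ is compact. So the sum is bounded by a constant times $\int_{U_J(\A)}\lVert xw_J\rVert^{-s}dx$. By the Gindikin--Karpelevich formula \cite{Lan71}, this integral converges if $\langle s\lambda-\rho,\alpha^\vee\rangle>1$ for every root $\alpha$ in the inversion set of the cell. Here $\lambda=\varepsilon_1+\dots+\varepsilon_4$ in standard coordinates, and $\rho$ is half the sum of the positive roots.

For $k=2$, the roots that can occur are $\varepsilon_l-\varepsilon_{l'}$ with $l\le4<l'\le8$. For $k=3$, they are $\varepsilon_l+\varepsilon_{l'}$ with $l<l'\le4$, and $\varepsilon_l\pm\varepsilon_{l'}$ with $l\le4<l'\le6$. When $s>\iota-1$, the inequality holds for all of these except $\varepsilon_1-\varepsilon_8$, respectively $\varepsilon_1+\varepsilon_5$. The exceptional root is the highest one with $\langle\lambda,\alpha^\vee\rangle=1$. An inversion set containing it contains all roots with $\langle\lambda,\alpha^\vee\rangle=1$, and their sums, so it belongs to the open cell.
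\end{proof}

Call $m$ \emph{exceptional} for $J$ if $\nu_J(y^{(m)})\ge2h_m$. By \eqref{eq:haar}, if no $m$ is exceptional, then
\begin{equation}\label{eq:decay}
\nu_J(y)-2\sum_iy_i\le-\sum_mt_m.
\end{equation}
In the next lemma we identify $W=F$ with each copy of $\Lambda\otimes\Q$ by means of $\pi_i$.

\begin{lemma}\label{lem:rays}
Let $w\in\hY(\Q)$ lie over $C_J$, with $\inv(w)\in B^\circ$ and $g$ irreducible. If $m$ is exceptional for $J$, then one of the following holds.
\begin{itemize}
\item[(A)] We have $k=m=3$ and $\beta g'(\theta)\in\ell_2\ell_3\,\Q^\times F^{\times2}$.
\item[(B)] We have $m=k+1$, $\nu_J(y^{(m)})=2h_m$ and $\lambda_J(y^{(m)})=1$. There are an index $i$ and a vector $v\in F$, spanning $E_{i'}$ for every $i'\ne i$, such that $\beta v^2g'(\theta)\in\ell_i\Q^\times$.
\end{itemize}
In particular, $w$ is distinguished.
\end{lemma}

\begin{proof}
Write $h=h_m$ and $\nu=\nu_J(y^{(m)})$. Put
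\[
n=\dim(W\cap E^{(m)})=\dim\bigcap_iE_i,\qquad d=\dim(W\cap E^{(m)\perp})=\dim\bigcap_iE_i^\perp,
\]
where $E_i^\perp$ is taken with respect to $A_i$. On $J$, the function $y^{(m)}$ takes the values $-1$, $0$, $1$ with multiplicities $n$, $d-n$, $4-d$. Two of the $A_i$ cannot have a common isotropic plane, since $g$ would then be a square. So $n\le1$, and if $d=2$ then at most one $m_i$ equals $2$. Summing the negative weights listed above gives
\[
\nu=\begin{cases}d(m+d-4)&\text{if }n=0,\\
(d-1)(m+d-4)+d+1&\text{if }n=1,\ k=2,\\
(d-1)(m+d-4)+4&\text{if }n=1,\ k=3.\end{cases}
\]
We also recall that $\Tr(\gamma\theta^l)=0$ for $l=0,1,2$ exactly when $\gamma g'(\theta)\in\Q$.

Suppose that $n=0$. If $d=0$, then $\nu=0$. If $d=1$, then $\nu=m-3<2h$. If $d=2$, then $m\le h+1$ and $\nu\le2h-2$. If $d=3$, then $m=h$ and $\nu=3h-3$, which is less than $2h$ unless $h=3$. In that last case the three hyperplanes $E_i^\perp$ coincide, so $E_i=\Q\cdot v/\ell_i$ for a single $v\ne0$. These lines are isotropic, so $\Tr(\beta v^2/\ell_i)=0$ for $i=1,2,3$. The products $\ell_1\ell_2$, $\ell_1\ell_3$, $\ell_2\ell_3$ span the same space as $1,\theta,\theta^2$. Hence $\beta v^2g'(\theta)\in\ell_2\ell_3\Q^\times$, which is (A).

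Suppose that $n=1$, and let $v$ span $\bigcap E_i$. Then $h=k$. Since $v$ and $\theta v$ are independent, $d\le2$. If $d=1$, then $\nu=2k-2$. If $d=2$, then $\nu=m+k-1$ and $m\le k+1$. So $m$ is exceptional only if $d=2$ and $m=k+1$, and then $\nu=2h$ and $\lambda_J(y^{(m)})=1$. Let $i$ be the index with $m_i=2$. The plane $E_i=E_i^\perp$ equals $\bigcap_{i'}E_{i'}^\perp$, so it is orthogonal to $v$ for both $A_1$ and $A_2$. It therefore contains $v/\ell_i$ and $\theta v/\ell_i$. Its isotropy for $A_i$ gives $\Tr(\beta v^2\theta^l/\ell_i)=0$ for $l=0,1,2$, which is (B).
\end{proof}

Let $\epsilon_\infty=3/4$ in the real case and $\epsilon_\infty=1/2$ in the complex case. From now on, assume that $M_0$ is so large that $j$ is a unit outside $S$.

\begin{lemma}\label{lem:upper}
Let $n_b$ be the number of admissible classes for $b$. Then
\[
\limsup_{T\to\infty}\frac1{T^\iota}\sum_{b\in\cF(T)}n_b\le2^r\cdot6\epsilon_\infty\vol(\Omega)\prod_{p\in S}\vol(D_p)\prod_{p\notin S}\frac{\vol\hY(\Z_p)}{\vol G(\Z_p)}.
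\]
\end{lemma}

\begin{proof}
We first choose a test function $\phi$. Write $O_p(w)=\int_{G(\Q_p)}\phi_p(\gamma w)\,d\gamma$. Over $B^\circ(\Q_p)$ the action of $G(\Q_p)$ is proper, and the space of orbits is locally a finite union of copies of the base. So we can prescribe $O_p$ as follows.
\begin{itemize}
\item For $p\in S$, let $O_p$ be the indicator function of the orbits over $D_p$ for which $\beta$ has even valuations.
\item Let $O_\infty=\psi\circ\inv$, where $\psi\ge1_\Omega$ is continuous, is invariant under the scalar $-1$, and is supported in a small neighbourhood of $\Omega$.
\end{itemize}
For $p\notin S$, let $\phi_p$ be $\vol(G(\Z_p))^{-1}$ times the indicator function of $\hY(\Z_p)$.

Let $w$ have invariant $b\in\cF(T)$ and admissible class $\beta$. Then $O_p(w)=1$ for $p\in S$, and $O_\infty(w/T)\ge1$. For $p\notin S$, use the notation of Lemma \ref{lem:local} and choose an ideal $I$ of $\mathfrak{o}$ with $\beta\mathfrak{a}I^2=\mathfrak{d}^{-1}\mathfrak{o}$. The lattice $I\mathfrak{c}_i^{-1}$ is self-dual for $A_i$, and so is isometric to $\Lambda\otimes\Z_p$. These $k$ lattices intersect in $I$. The determinant of $A_1$ on $I$ is $u_1^2$ times a unit, so $w$ generates $\wedge^4I$. Hence the orbit of $w$ meets $\hY(\Z_p)$, and $O_p(w)\ge1$.

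Let $\mathcal{X}$ be the set of $w\in\hY(\Q)$ over $B^\circ$ that are not distinguished and have $g$ irreducible. By Lemmas \ref{lem:hecke} and \ref{lem:orbits}, each admissible class gives two $G(\Q)$-orbits in $\mathcal{X}$, with stabilisers of order $2$. Unfolding, we get
\[
\sum_{b\in\cF(T)}n_b\le\int_{G(\A)/G(\Q)}\sum_{w\in\mathcal{X}}\phi_T(\gamma w)\,d\gamma.
\]
For $\gamma\in(\mathcal{C}\times G(\widehat\Z))a_y$, the vectors that contribute have bounded denominator and satisfy $\lVert a_yw\rVert\ll T$. By Lemma \ref{lem:rays} they lie over cells with no exceptional index. So Lemma \ref{lem:cell}, \eqref{eq:siegel} and \eqref{eq:decay} show that $T^{-\iota}$ times the integrand has an integrable majorant independent of $T$. For each $\gamma$, we may apply \eqref{eq:peyre} to the test function $w\mapsto\phi(\gamma w)$. Fatou's lemma then bounds the limsup by
\[
2^k\prod_{p\le\infty}\int\phi_p\,\lvert\omega\rvert.
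\]

It remains to evaluate the factors at $S$ and $\infty$. By Lemmas \ref{lem:orbits} and \ref{lem:jacobian}, the factor at $p\in S$ is $\lvert j\rvert_p\vol(D_p)\epsilon_p$. Here $\epsilon_p$ is $2/\lvert\mu_2(F\otimes\Q_p)\rvert$ times the number of unit classes $\beta$ for which every $Q_{\beta\ell_i}$ is split.
\begin{itemize}
\item At odd $p$, there are $\lvert\mu_2(F\otimes\Q_p)\rvert$ unit classes, and half of them give $Q_\beta$ square determinant. So $\epsilon_p\le1$.
\item If $(r,p)=(1,11)$, the splitting of $Q_{\beta\ell_2}$ further requires $-\beta_1\beta_2$ to be a square. So $\epsilon_{11}\le1/2$.
\item At $2$, there are $64$ quadruples of unit classes with square product. The form $\langle\beta_1,\dots,\beta_4\rangle$ is split when exactly two of the $\beta_l$ are $3\bmod4$, which happens for $48$ of them. So $\epsilon_2=2\cdot48/16=6$.
\end{itemize}
At $\infty$, signature $(2,2)$ holds for $6$ sign vectors in the real case and for $2$ in the complex case. The factor is thus $\lvert j\rvert_\infty\int\psi$ times $2\cdot6/16$ or $2\cdot2/8$, that is, times $\epsilon_\infty$. The product formula removes $j$, and we let $\int\psi$ tend to $\vol(\Omega)$.
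\end{proof}

\subsection{The size of the family}

The map $b\mapsto g_b$ is finite, it is \'etale away from $u_1\cdots u_k=0$, and no $u_i$ divides $\Delta$. So $\Delta$ is a squarefree polynomial, and $\vol(D_p)=1+O(p^{-2})$. We take $M_0$ large enough that all the $D_p$ have positive volume.

\begin{lemma}\label{lem:sieve}
We have $\#\cF(T)\sim T^\iota\vol(\Omega)\prod_p\vol(D_p)$.
\end{lemma}

\begin{proof}
Consider the $b\in\Z^5\cap T\cdot\Omega$ that satisfy the conditions at $S$ and have $p^2\mid\Delta$ for some $p>M$. We must show that their number, divided by $T^\iota$, has limsup tending to $0$ as $M\to\infty$.

The locus where $\Delta=u_1\cdots u_k=0$, or where $g$ has a triple root or two double roots, has codimension two in $B$. Ekedahl's sieve, in the form \cite[Lemma 5.1]{Poo03}, disposes of the $b$ that reduce into this locus modulo a prime $p>M$. Let $\mathcal{E}$ be the set of remaining $b$. For each of them, fix $p>M$ such that $p^2\mid\Delta$, $p\nmid u_1\cdots u_k$, and $g$ has one double root and two simple roots modulo $p$.

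\emph{An integral orbit attached to $p$.} Take $\beta=1/g_b'(\theta)$, and let $I_0=\langle1,u_1\theta,\zeta_2,\zeta_3\rangle_\Z$. By \eqref{eq:section}, the forms $A_i=Q_{\beta\ell_i}$ are integral on $I_0$. They are split, because they have square determinant and the vector $1$ is isotropic.

We have $I_0\otimes\Z_p=\Z_p[\theta]=R_1\times R_2$, where $R_1=\Z_p[\xi]$ is a local quadratic ring with $\xi^2\in p^2\Z_p$. On $R_1$, we can write $\beta=e\eta^2/(2\xi)$ with $e\in\Z_p^\times$ and $\eta\in R_1^\times$. Let $I$ be the lattice that agrees with $I_0$ away from $p$ and has
\[
I\otimes\Z_p=\eta^{-1}\langle p,\xi/p\rangle_{\Z_p}\times R_2.
\]
This $\Z_p$-lattice is stable under $\theta$ and self-dual for $A_1$, hence for every $A_i$. It meets $\Q_p\cdot1$ in $p\Z_p\cdot1$.

For each $i$, embed $2I$ in a maximal even lattice $\Lambda_i$ for $A_i$. Each $\Lambda_i$ is isometric to $\Lambda$. Choosing the isometries suitably, we obtain an integral vector $w_b\in\hY(\Q)$ with $\inv(w_b)=16\cdot b$. Since $2A_2(1,\zeta_2)=-2$, and $\Lambda_2$ agrees with $I$ at $p$, we have
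\begin{equation}\label{eq:line}
\Lambda_2\cap\Q\cdot1\subset\tfrac p2\Z\cdot1.
\end{equation}
Put $\mathcal{X}=\bigcup_{b\in\mathcal{E}}G(\Z)w_b$. Choose $\phi_\infty$ with compact support over $B^\circ(\R)$ and with orbital integrals at least $1$ over $16\cdot\Omega$. Then
\[
\#\mathcal{E}\ll\int_{G(\R)/G(\Z)}\sum_{w\in\mathcal{X}}\phi_\infty(\gamma w/T)\,d\gamma.
\]
We apply \eqref{eq:siegel}, and treat each chamber and each cell separately.

\emph{Cells with no exceptional index.} Over $B^\circ$, consider the pairs $(W,[v])$, where $[v]\in\mathbb{P}(W)$ satisfies $A_1(v,\theta^lv)=0$ for $l=0,1,2$. They form a $G$-equivariant finite cover of an open subset of $Y$. The group $G$ is connected, and the stabiliser $P_0$ moves every point of the fibre, so this cover has no rational section. Hence $\mathcal{X}$ lies over a thin subset of $Y(\Q)$ that is independent of $T$ and $M$. Thin subsets of flag varieties have density zero \cite[Theorem 1.2]{BL19}. For fixed $y$, the number of $w\in\mathcal{X}$ with $\lVert a_yw\rVert\ll T$ is therefore $o(T^\iota)$. By Lemma \ref{lem:cell}, \eqref{eq:decay} and dominated convergence, these cells contribute $o(T^\iota)$.

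\emph{Cells with an exceptional index.} Let $w\in\mathcal{X}$ lie over such a cell, which cannot be the open one. Apply Lemma \ref{lem:rays} with $\beta g'(\theta)\in\Q^\times$. The condition at $7$ excludes (A), and forces $i=1$ in (B). So $m=k+1$ is the only exceptional index, and $v^2\in\Q$. As $F$ has no quadratic subfield, $v\in\Q$. Thus the first basis vector $f$ of the second copy of $\Lambda$ corresponds to a rational multiple of $1\in F$. By \eqref{eq:line}, this multiple is at least $M/2$ in absolute value.

Suppose that $\phi_\infty(\kappa a_yw/T)\ne0$. The norm on $F\otimes\R$ with square $\sum_{\sigma\colon F\to\mathbb{C}}\lvert\sigma(\beta v^2)\rvert$ depends only on the real pencil, and varies continuously with it. By compactness of the support of $\phi_\infty$, it is uniformly comparable to $\lVert\kappa a_y\pi_2(v)\rVert$. Since $\lvert\sigma(g_b'(\theta))\rvert\ll T^2$, the vector $1$ has norm $\gg1/T$. Hence
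\[
e^{-t_{k+1}}\ge e^{-y_2}\asymp\lVert\kappa a_yf\rVert\gg M/T.
\]
Put $t=t_{k+1}$ and $t'=\sum_{m\ne k+1}t_m$. Then $\nu_J-2\sum y_i\le-t'$ and $\lambda_J\le t+4t'$. By the second bound of Lemma \ref{lem:cell}, the cell contributes
\[
\ll T^\iota\int_{e^t\ll T/M}e^{-t'}\bigl(e^{t+4t'}/T\bigr)^{1/8}\,dt_1\cdots dt_{2k}\ll T^\iota M^{-1/8}.
\]
This gives the required estimate.
\end{proof}

\subsection{From the family to fields}\label{sec:end}

\begin{lemma}\label{lem:mult}
A cubic field of $2$-rank $r$ is isomorphic to $K_b$ for at most $O(1)$ elements $b\in\cF(T)$, uniformly in the field and in $T$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:marked}, there are at most $7$ choices for $F_b$. The order $R_g\subset F_b$ attached to the binary form $g$ has discriminant $\Delta$. This is squarefree outside $S$ and has bounded valuation at the primes of $S$. So $R_g$ has bounded index in the maximal order, and there are $O(1)$ choices for it.

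By B\'erczes--Evertse--Gy\H{o}ry \cite{BEG04}, the irreducible binary quartic forms with a given order fall into an absolutely bounded number of $\mathrm{GL}_2(\Z)$-classes. The group $\mathrm{GL}_2(\Z)$ acts properly on real quartic forms of nonzero discriminant, and $g/T^2$ lies in a fixed compact set of such forms. So each class contributes $O(1)$ forms. Each form comes from at most $2^k$ points $b$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:quant}]
Since $Y$ has a cell decomposition and Picard rank one, $\vol\hY(\Z_p)=1+O(p^{-2})$. The same estimate holds for $\vol G(\Z_p)$ and $\vol(D_p)$. We may therefore fix $M_0$ so large that
\[
\prod_{p\notin S}\frac{\vol\hY(\Z_p)}{\vol G(\Z_p)\vol(D_p)}\le\frac76.
\]
By Lemmas \ref{lem:upper} and \ref{lem:sieve}, the average of $n_b$ over $\cF(T)$ has limsup at most $7\epsilon_\infty2^r$. By Lemma \ref{lem:hecke}, we have $n_b\ge4\epsilon_\infty2^{c(b)}$ in both signatures. Hence
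\[
\limsup_{T\to\infty}\frac1{\#\cF(T)}\sum_{b\in\cF(T)}2^{c(b)-r}\le\frac74.
\]
By Lemma \ref{lem:marked}, each summand is either $1$ or at least $2$. So $c(b)=r$ for a proportion at least $1/4-o(1)$ of the $b\in\cF(T)$.

Lemmas \ref{lem:sieve} and \ref{lem:mult} now give $\gg T^\iota$ distinct cubic fields of the chosen signature, with $2$-rank exactly $r$ and discriminant $O(T^{12})$. Taking $T$ to be a small constant times $X^{1/12}$ gives $\gg X^{\iota/12}$ fields with $\lvert\Disc K\rvert<X$. Since $\iota=8$ for $r\le2$ and $\iota=7$ for $r=3$, both theorems follow.
\end{proof}

\begin{thebibliography}{BSSS26}

\bibitem[BEG04]{BEG04} A. B\'erczes, J.-H. Evertse and K. Gy\H{o}ry, \emph{On the number of equivalence classes of binary forms of given degree and given discriminant}, Acta Arith. \textbf{113} (2004), 363--399.

\bibitem[Bha05]{Bha05} M. Bhargava, \emph{The density of discriminants of quartic rings and fields}, Ann. of Math. \textbf{162} (2005), 1031--1063.

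\bibitem[BH22]{BH22} M. Bhargava and W. Ho, \emph{On average sizes of Selmer groups and ranks in families of elliptic curves having marked points}, arXiv:2207.03309.

\bibitem[BHS20]{BHS20} M. Bhargava, J. Hanke and A. Shankar, \emph{The mean number of $2$-torsion elements in the class groups of $n$-monogenized cubic fields}, arXiv:2010.15744.

\bibitem[BL19]{BL19} T. Browning and D. Loughran, \emph{Sieving rational points on varieties}, Trans. Amer. Math. Soc. \textbf{371} (2019), 5757--5785.

\bibitem[BSS25]{BSS25} M. Bhargava, A. Shankar and A. Swaminathan, \emph{The second moment of the size of the $2$-class group of monogenized cubic fields}, arXiv:2506.05539.

\bibitem[BSSS26]{BSSS26} M. Bhargava, A. Shankar, A. Siad and A. Swaminathan, \emph{The existence of infinitely many cubic fields with class group of exact $2$-rank $1$}, arXiv:2602.06894.

\bibitem[BSW22]{BSW22} M. Bhargava, A. Shankar and X. Wang, \emph{Squarefree values of polynomial discriminants I}, Invent. Math. \textbf{228} (2022), 1037--1073.

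\bibitem[FMT89]{FMT89} J. Franke, Yu. I. Manin and Yu. Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. \textbf{95} (1989), 421--435.

\bibitem[GL19]{GL19} J. Gillibert and A. Levin, \emph{Elliptic surfaces over $\mathbb{P}^1$ and large class groups of number fields}, Int. J. Number Theory \textbf{15} (2019); arXiv:1811.08166.

\bibitem[Hec81]{Hec81} E. Hecke, \emph{Lectures on the theory of algebraic numbers}, Graduate Texts in Mathematics 77, Springer, 1981.

\bibitem[Hei71]{Hei71} H. Heilbronn, \emph{On the $2$-classgroup of cubic fields}, Studies in Pure Mathematics, Academic Press, 1971, 117--119.

\bibitem[Kul18]{Kul18} A. Kulkarni, \emph{An explicit family of cubic number fields with large $2$-rank of the class group}, Acta Arith. \textbf{182} (2018); arXiv:1610.07668.

\bibitem[Lan71]{Lan71} R. P. Langlands, \emph{Euler products}, Yale University Press, 1971.

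\bibitem[Nak88]{Nak88} S. Nakano, \emph{Construction of pure cubic fields with large $2$-class groups}, Osaka J. Math. \textbf{25} (1988), 161--170.

\bibitem[Pey95]{Pey95} E. Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. \textbf{79} (1995), 101--218.

\bibitem[Poo03]{Poo03} B. Poonen, \emph{Squarefree values of multivariable polynomials}, Duke Math. J. \textbf{118} (2003), 353--373.

\bibitem[PR94]{PR94} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[SS25]{SS25} A. Shnidman and A. Siad, \emph{Hecke reciprocity and class groups}, arXiv:2506.13749.

\bibitem[SSS23]{SSS23} A. Shankar, A. Siad and A. Swaminathan, \emph{Counting integral points on symmetric varieties with applications to arithmetic statistics}, arXiv:2304.01050.

\bibitem[Swa20]{Swa20} A. Swaminathan, \emph{A new parametrization for ideal classes in rings defined by binary forms, and applications}, arXiv:2011.13578.

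\bibitem[Woo14]{Woo14} M. M. Wood, \emph{Parametrization of ideal classes in rings associated to binary forms}, J. Reine Angew. Math. \textbf{689} (2014), 169--199.

\end{thebibliography}

\end{document}
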